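\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}

\begin{document}

\title[Embeddings of arbitrary index]{Approximate unitary equivalence of arbitrary index embeddings of AFD von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to approximate unitary equivalence, the embeddings with conditional expectation of an AFD von Neumann algebra into an arbitrary von Neumann algebra, both with separable preduals.
The complete invariant is the Markov map induced between the flows of weights, and the distance between two classes is given by an exact formula in this invariant.
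This removes from Shimada's theorem on endomorphisms of the AFD factors the assumptions on the index, on the centers and types, and on the approximate finiteness of the target.
The assumption on the domain is shown to be necessary, and the range of the invariant is described for targets of type III.
As an application, we extend the Haagerup--St\o rmer criterion for the equivalence of two normal states to two arbitrary families of normal states of an AFD algebra.
\end{abstract}

\maketitle

\section{Introduction}
This paper determines when two embeddings with conditional expectation of an approximately finite dimensional (AFD) von Neumann algebra $N$ into a von Neumann algebra $M$ are approximately unitarily equivalent (Theorem \ref{main}).
Such an embedding $\rho$ comes with a faithful normal left inverse $\Phi:M\to N$, and the approximation is required to hold for the left inverses, in the norm of the predual.
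The canonical extension of $\Phi$ restricts to a Markov map $T_\Phi$ from the flow of weights of $M$ to that of $N$.
We show that $T_\Phi$ is a complete invariant, and that it also gives the exact error of the best approximation when two embeddings are not equivalent.

The question comes from the classification of group actions, where one has to know which automorphisms and endomorphisms are limits of inner perturbations of a given one.
Kawahigashi--Sutherland--Takesaki \cite{KST} proved the result, announced by Connes, that an automorphism of an AFD factor is approximately inner exactly when its Connes--Takesaki module is trivial.
Masuda--Tomatsu \cite{MT} obtained the counterpart for finite index endomorphisms, using the canonical extension of Izumi \cite{I}.
Shimada \cite{S} then compared any two finite index endomorphisms of an AFD factor of type III by means of the Rohlin property of the trace-scaling flow.
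His theorem is the one we improve.
An ultraproduct criterion, again for finite index, is given by Tomatsu \cite{To}.
At the other extreme, an embedding of $\C$ with expectation is just a faithful normal state, and these were classified by Connes--St\o rmer \cite{CS} for factors of type $\mathrm{III}_1$ and by Haagerup--St\o rmer \cite{HS} in general.
Uniqueness theorems for maps from C$^*$-algebras into factors (see Hua--White \cite{HW} and the references there) are of a different nature, since they do not involve left inverses.

Theorem \ref{main} covers both Shimada's setting and that of states.
The index is arbitrary, the two algebras may be different, neither has to be a factor or of a given type, and $M$ need not be AFD.
Infinite index produces new equivalence classes already for endomorphisms of the Powers factors (Corollary \ref{powers}).
The remaining assumption is the best possible one: the criterion holds for all $M$ only if $N$ is AFD (Proposition \ref{sharp}).
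In the appendix we go beyond embeddings.
We show that two families of normal states of an AFD algebra are simultaneously approximately unitarily equivalent if and only if their Haagerup densities have the same joint moments over the flow of weights (Theorem \ref{families}).

Our proof does not use the Rohlin property.
It combines the theorem of Haagerup--St\o rmer with approximation by finite dimensional subalgebras with expectation, which rests on the classification of the AFD factors.
Both tools have been used before for the \emph{existence} of embeddings.
Haagerup--Musat \cite{HM} used \cite{HS} to embed the AFD factor of type $\mathrm{III}_1$ with expectation into a type III factor whose flow of weights has an invariant normal state.
Gao--Huang--Zhu \cite[Proposition 3.2]{GHZ} recently showed, for algebras of type III with $N$ AFD, that an equivariant Markov map between the flows yields an embedding with expectation of $N$ into a corner of $M$.
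The last assertion of Theorem \ref{main}, which prescribes the invariant and allows $N$ of any type, is a refinement of their result, and we do not claim its underlying idea.
Our contribution lies in the uniqueness, the distance formula and the theorem on families.

\section{Preliminaries}
\subsection{Notations}
All von Neumann algebras in this paper have separable preduals.
Such an algebra is AFD if and only if it is injective (\cite{C}, \cite[Chapter XVI]{T}).
We abbreviate ``unital completely positive'' to ``ucp'', and $\Z(M)$ is the center of $M$.
For $\varphi\in M_*^+$ and $a\in M$, we write $s(\varphi)$ for the support of $\varphi$, and $a\varphi a^*:=\varphi(a^*\cdot a)$.
For a map $\Phi$ defined on $M$ and a unitary $u\in M$, we put $\Phi^u:=\Phi\circ\Ad u^*$.

\subsection{The theorem of Haagerup and St\o rmer}
Let $\tilde M$ be the continuous core of $M$, with dual action $\theta$ and canonical trace $\tau=\tau_M$.
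Thus $\tilde M^\theta=M$ and $\tau\circ\theta_s=e^{-s}\tau$.
The flow of weights is $(\Z(\tilde M),\theta)$.
Let $W(x):=\int_\R\theta_s(x)\,ds$ be the operator valued weight from $\tilde M$ to $M$.
The Haagerup density $h_\varphi$ of $\varphi\in M_*^+$ is defined by $\varphi\circ W=\tau(h_\varphi\,\cdot)$.
It has support $s(\varphi)$ and satisfies $\theta_s(h_\varphi)=e^{-s}h_\varphi$.
The map $\varphi\mapsto h_\varphi$ extends to an $M$-bimodule map from $M_*$ into the $\tau$-measurable operators, which is continuous for the measure topology \cite[Chapter II]{Te}.
If $\varphi$ is faithful, then $\tilde M=M\rtimes_{\sigma^\varphi}\R$, with canonical unitaries $h_\varphi^{it}$.

As in \cite[Section 3]{HS}, put
\[ e_\varphi:=1_{(1,\infty)}(h_\varphi),\qquad \hat\varphi(z):=\tau(e_\varphi z)\quad(z\in\Z(\tilde M)). \]
It is shown there that
\begin{equation}\label{recover}
\tau(e_\varphi x)=\varphi(x)\qquad(x\in M).
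\end{equation}
Let $v$ be a partial isometry with $v^*v\geq s(\varphi)$, let $c>0$, and let $s(\psi)\perp s(\varphi)$.
The definition gives
\begin{equation}\label{rules}
\widehat{v\varphi v^*}=\hat\varphi,\qquad \widehat{c\varphi}=c\,\hat\varphi\circ\theta_{\log c},\qquad \widehat{\varphi+\psi}=\hat\varphi+\hat\psi .
\end{equation}
For a projection $q\in M$, the core of $qMq$ is $q\tilde Mq$, with the restricted trace and action, and its center is $\Z(\tilde M)q$.
So if $\varphi$ and $\psi$ are supported under $q$, the number $\|\hat\varphi-\hat\psi\|$ is the same in $M$ and in $qMq$.

\begin{theo}[{Haagerup--St\o rmer \cite[Main Theorem]{HS}}]\label{HS}
Let $M$ be a von Neumann algebra.

\textup{(1)} For $\varphi,\psi\in M_*^+$, we have $\inf_u\|u\varphi u^*-\psi\|=\|\hat\varphi-\hat\psi\|$, where $u$ runs over the unitaries of $M$.
In particular, $\|\hat\varphi-\hat\psi\|\leq\|\varphi-\psi\|$.

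\textup{(2)} Every $\chi=\hat\varphi$ satisfies $\chi\circ\theta_s\geq e^{-s}\chi$ for $s\geq0$.
If $M$ is properly infinite and has no summand of type $\mathrm{I}$, then every $\chi\in\Z(\tilde M)_*^+$ satisfying these inequalities equals $\hat\varphi$ for some $\varphi\in M_*^+$.
\end{theo}

On any flow of weights, define
\[ K(z):=\int_0^\infty e^{-t}\theta_{-t}(z)\,dt . \]

\begin{lemm}\label{K}
For any von Neumann algebra $N$, the operator $K$ on $\Z(\tilde N)$ is injective, and
\[ \|K(z)\|=\sup\{|\hat\omega(z)|/\omega(1)\mid 0\neq\omega\in N_*^+\}. \]
In particular, the functionals $\hat\omega$ separate the points of $\Z(\tilde N)$.
\end{lemm}
\begin{proof}
For $s>0$, put $L_s:=(1-e^{-s})^{-1}(\theta_s-e^{-s}\id)$.
A change of variables gives
\begin{equation}\label{LK}
L_sK(z)=KL_s(z)=\frac{1}{e^s-1}\int_0^se^t\theta_t(z)\,dt,
\end{equation}
which tends to $z$ $\sigma$-weakly as $s\to0$.
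So $K$ is injective.
By Theorem \ref{HS} (2), the functional $\hat\omega\circ L_s$ is positive, and its value at $1$ is $\omega(1)$.
Hence $|\hat\omega(z)|=\lim_{s\to0}|\hat\omega(L_sK(z))|\leq\omega(1)\|K(z)\|$.

For the opposite inequality, we may treat the type III part and the semifinite part of $N$ separately.
Let $N$ be of type III and let $\mu$ be a normal state of $\Z(\tilde N)$.
By \eqref{LK}, $\mu\circ K\circ L_s$ is positive for all $s>0$.
Theorem \ref{HS} (2) gives a state $\omega$ with $\hat\omega=\mu\circ K$, and we take the supremum over $\mu$.

Let $N$ have a faithful normal semifinite trace $\Tr$.
Then $\tilde N=N\otimes L^\infty(\R)$, with $\theta_s(x)(t)=x(t-s)$ and $\tau=\Tr\otimes e^{-t}dt$, and the density of $\Tr(a\,\cdot)$ is $t\mapsto e^ta$.
For $r\in\R$ and a nonzero projection $p$ of finite trace, put $\omega:=e^{-r}\Tr(p\,\cdot)$.
Then $e_\omega=p\otimes1_{(r,\infty)}$, so that
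\[ \frac{\hat\omega(z)}{\omega(1)}=\frac{\Tr(p\,K(z)(r))}{\Tr(p)},\qquad\text{where } K(z)(r)=e^r\int_r^\infty e^{-t}z(t)\,dt\in\Z(N). \]
Every nonzero central projection of $N$ dominates such a $p$.
So the supremum of the absolute values over $p$ and $r$ is $\|K(z)\|$.
\end{proof}

\subsection{A topology on the set of embeddings}
A normal ucp map $\Phi:M\to N$ will be called a \emph{left inverse} if $\Phi\circ\rho=\id_N$ for some normal $*$-homomorphism $\rho:N\to M$.
We do not require $\Phi$ to be faithful or $\rho$ to be unital.
Since $\rho(N)$ lies in the multiplicative domain of $\Phi$, we have
\begin{equation}\label{bimod}
\Phi(\rho(a)x\rho(b))=a\Phi(x)b\qquad(a,b\in N,\ x\in M).
\end{equation}
Let $\Emb(N,M)$ be the set of such pairs $(\rho,\Phi)$ with $\Phi$ faithful.
These are exactly the pairs $(\rho,\rho^{-1}\circ E)$, where $\rho$ is a unital normal embedding and $E$ is a faithful normal conditional expectation onto $\rho(N)$.
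Following Masuda--Tomatsu \cite{MT}, we write $(\rho_n,\Phi_n)\to(\sigma,\Psi)$ if
\[ \|\omega\circ\Phi_n-\omega\circ\Psi\|\to0\qquad(\omega\in N_*). \]
Two pairs $(\rho,\Phi)$ and $(\sigma,\Psi)$ are \emph{approximately unitarily equivalent} if $(\Ad u_n\circ\rho,\Phi^{u_n})\to(\sigma,\Psi)$ for some unitaries $u_n\in M$.
The next fact is well known for endomorphisms.

\begin{lemm}\label{strong}
If $(\rho_n,\Phi_n)\to(\sigma,\Psi)$ in $\Emb(N,M)$, then $\rho_n(a)\to\sigma(a)$ in the strong$^*$ topology for every $a\in N$.
\end{lemm}
\begin{proof}
Let $\omega$ be a faithful normal state of $N$, and put $y_n:=\rho_n(a)-\sigma(a)$.
By \eqref{bimod},
\[ \omega(\Phi_n(y_n^*y_n))=\omega(a^*a)-2\operatorname{Re}\omega(a^*\Phi_n(\sigma(a)))+\omega(\Phi_n(\sigma(a^*a)))\to0 . \]
Hence $\omega(\Psi(y_n^*y_n))\to0$, and $\omega\circ\Psi$ is faithful.
The same argument applies to $a^*$.
\end{proof}

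For any two left inverses $\Phi,\Psi:M\to N$, we define
\begin{align*}
D(\Phi,\Psi)&:=\sup_S\ \inf_u\ \max_{\omega\in S}\|\omega\circ\Phi^u-\omega\circ\Psi\|,\\
\delta(\Phi,\Psi)&:=\sup\{\|\widehat{\omega\circ\Phi}-\widehat{\omega\circ\Psi}\|\mid \omega\text{ is a normal state of }N\}.
\end{align*}
Here $S$ runs over the nonempty finite subsets of the unit ball of $N_*$, and $u$ over the unitaries of $M$.
Since $N_*$ is separable, $D(\Phi,\Psi)=0$ if and only if there is a sequence of unitaries $u_n$ with $\omega\circ\Phi^{u_n}\to\omega\circ\Psi$ in norm for all $\omega\in N_*$.
Thus $D$ induces a metric on the set of approximate unitary equivalence classes in $\Emb(N,M)$.

Left inverses with finite dimensional range have a simple form.
Let $F=\bigoplus_kM_{d_k}(\C)$ be finite dimensional, with matrix units $\{e^k_{ij}\}$, and let $\omega_k$ be the state of $F$ with $\omega_k(e^k_{11})=1$.
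For a $*$-homomorphism $\rho:F\to M$ and a family $\chi=(\chi_k)$ in $M_*$, put
\begin{equation}\label{Lambda}
\Lambda_{\rho,\chi}(x):=\sum_{k,i,j}\chi_k\bigl(\rho(e^k_{1i})x\rho(e^k_{j1})\bigr)e^k_{ij}\qquad(x\in M).
\end{equation}
The $k$-th block of $\Lambda_{\rho,\chi}$ has norm at most $\|\chi_k\|$, because it is a contraction $M\to M_{d_k}(\C)\otimes M$ followed by $\id\otimes\chi_k$.
If each $\varphi_k$ is a normal state with $s(\varphi_k)\leq\rho(e^k_{11})$, then $\Lambda_{\rho,\varphi}$ is a left inverse of $\rho$.
By \eqref{bimod}, every left inverse $\Phi$ of $\rho$ is of this form, with $\varphi_k=\omega_k\circ\Phi$.

\subsection{Canonical extension of embeddings}
Let $(\rho,\Phi)\in\Emb(N,M)$ and let $\varphi\in N_*^+$ be faithful.
Both $\rho$ and $\Phi$ intertwine the modular groups of $\varphi$ and $\varphi\circ\Phi$.
Therefore their tensor products with $\id_{B(L^2\R)}$ restrict to a normal embedding $\tilde\rho:\tilde N\to\tilde M$ and a faithful left inverse $\tilde\Phi$ of it, with
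\[ \tilde\rho(ah_\varphi^{it})=\rho(a)h_{\varphi\circ\Phi}^{it},\qquad \tilde\Phi(xh_{\varphi\circ\Phi}^{it})=\Phi(x)h_\varphi^{it}\qquad(a\in N,\ x\in M). \]
These maps commute with $\theta$.
They are independent of $\varphi$, because the Connes cocycle of $\omega\circ\Phi$ with respect to $\varphi\circ\Phi$ is the image under $\rho$ of that of $\omega$ with respect to $\varphi$ \cite[Section IX.4]{T}.
The dual weight of $\varphi\circ\Phi$ is $\varphi\circ W\circ\tilde\Phi$, and its density is $\tilde\rho(h_\varphi)$.
Hence $\tau_N\circ\tilde\Phi=\tau_M$.

A \emph{Markov map} will mean a normal unital positive map $T:\Z(\tilde M)\to\Z(\tilde N)$ with $T\circ\theta_s=\theta_s\circ T$ for all $s$.
The support of $T$ is $\theta$-invariant, so $T$ is automatically faithful when $M$ is a factor.

\begin{lemm}\label{invariant}
For $(\rho,\Phi)\in\Emb(N,M)$, the restriction $T_\Phi:=\tilde\Phi|_{\Z(\tilde M)}$ is a faithful Markov map.
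It is the only map $\Z(\tilde M)\to\Z(\tilde N)$ satisfying
\[ \widehat{\omega\circ\Phi}=\hat\omega\circ T_\Phi\qquad(\omega\in N_*^+). \]
\end{lemm}
\begin{proof}
By \eqref{bimod} for $\tilde\Phi$, the center of $\tilde M$ is mapped into that of $\tilde N$.
This gives the first claim.
For faithful $\omega$, we have $e_{\omega\circ\Phi}=\tilde\rho(e_\omega)$, and so
\[ \widehat{\omega\circ\Phi}(z)=\tau_N(\tilde\Phi(\tilde\rho(e_\omega)z))=\tau_N(e_\omega T_\Phi(z)). \]
Faithful functionals are dense in $N_*^+$, and both sides are continuous in $\omega$ by Theorem \ref{HS} (1).
Uniqueness follows from Lemma \ref{K}.
\end{proof}

The map $T_\Phi$ also appears in \cite{HM} and \cite{GHZ}, as an obstruction to the existence of embeddings.

\section{The main theorem}
We can now state the classification.

\begin{theo}\label{main}
Let $N$ be an AFD von Neumann algebra and let $M$ be any von Neumann algebra, both with separable preduals.
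For $(\rho,\Phi),(\sigma,\Psi)\in\Emb(N,M)$, we have
\begin{equation}\label{formula}
D(\Phi,\Psi)=\|(T_\Phi-T_\Psi)\circ K\|,
\end{equation}
where the right hand side is the norm of an operator from $\Z(\tilde M)$ to $\Z(\tilde N)$.
Moreover, conditions \textup{(1)--(3)} below are equivalent.

\medskip

\textup{(1)} The Markov maps $T_\Phi$ and $T_\Psi$ coincide.

\textup{(2)} The pairs $(\rho,\Phi)$ and $(\sigma,\Psi)$ are approximately unitarily equivalent.

\textup{(3)} For each normal state $\omega$ of $N$, the state $\omega\circ\Psi$ lies in the norm closure of the unitary orbit of $\omega\circ\Phi$.

\medskip

If $M$ is of type $\mathrm{III}$, then every faithful Markov map $\Z(\tilde M)\to\Z(\tilde N)$ equals $T_\Phi$ for some $(\rho,\Phi)\in\Emb(N,M)$.
\end{theo}

\begin{rema}
Let $N=M$ be an AFD factor of type III, let $\rho$ have finite minimal index $d(\rho)^2$, and let $\Phi$ come from the minimal expectation.
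The extension used in \cite{I,MT,S} carries an extra factor $d(\rho)^{it}$, so in our notation it is $\tilde\rho\circ\theta_{-\log d(\rho)}$.
Its left inverse, denoted by $\phi_{\tilde\rho}$ in \cite{S}, is $\tilde\Phi\circ\theta_{\log d(\rho)}$.
Shimada's condition is that $\phi_{\tilde\rho}\circ\theta_{-\log(d(\rho)/d(\sigma))}$ and $\phi_{\tilde\sigma}$ agree on $\Z(\tilde M)$, and this says exactly that $T_\Phi=T_\Psi$.
So the main theorem of \cite{S} is this special case of (1) $\Leftrightarrow$ (2).
For automorphisms, (1) $\Leftrightarrow$ (3) is due to Haagerup--St\o rmer \cite{HS}.
\end{rema}

We give two consequences.

\begin{cor}\label{factor}
\textup{(1)} If $N$ is AFD and $M$ is any factor of type $\mathrm{III}_1$, then $\Emb(N,M)$ consists of exactly one approximate unitary equivalence class.

\textup{(2)} If $M$ is an AFD factor of type $\mathrm{III}$, then the classes in $\Emb(M,M)$ form a semigroup under composition, which is anti-isomorphic to the semigroup of all Markov maps on the flow of weights.
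\end{cor}
\begin{proof}
In (1) we have $\Z(\tilde M)=\C$, so there is exactly one Markov map.
In (2), the product of $(\rho,\Phi)$ and $(\sigma,\Psi)$ is $(\rho\circ\sigma,\Psi\circ\Phi)$, and $T_{\Psi\circ\Phi}=T_\Psi\circ T_\Phi$ by Lemma \ref{invariant}.
Both claims now follow from Theorem \ref{main}.
\end{proof}

\begin{cor}\label{powers}
Let $M$ be the AFD factor of type $\mathrm{III}_\lambda$, $0<\lambda<1$, and put $\ell:=-\log\lambda$.
The classes in $\Emb(M,M)$ correspond bijectively to the probability measures $\mu$ on $\R/\ell\mathbf{Z}$, by $T_\Phi=\int\theta_{-t}\,d\mu(t)$.
The distance between the classes of $\mu$ and $\nu$ is
\[ \int_0^\ell|((\mu-\nu)*\kappa)(t)|\,dt,\qquad\text{where }\kappa(t):=\frac{e^{-t}}{1-\lambda}\quad(0\leq t<\ell). \]
If $\mu$ has no atoms, its class contains no pair whose expectation has finite index.
\end{cor}
\begin{proof}
The flow of weights is the translation flow on $L^\infty(\R/\ell\mathbf{Z})$.
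The bounded operators on $L^1(\R/\ell\mathbf{Z})$ which commute with translations are the convolutions by finite measures, and the operator norm is the total variation \cite{We}.
Since $K=\int_0^\ell\kappa(t)\theta_{-t}\,dt$, the first two claims follow from Theorem \ref{main}.

If $E=\rho\circ\Phi$ has finite index, then $E-c\,\id$ is completely positive for some $c>0$ \cite{BDH}.
As $\tilde\rho\circ\tilde\Phi$ is a restriction of $E\otimes\id$, every nonzero projection $z\in\Z(\tilde M)$ satisfies $\tilde\rho(T_\Phi(z))\geq cz$, and hence $\|T_\Phi(z)\|\geq c$.
If $\mu$ has no atoms, this fails for the indicator function of a sufficiently short arc.
\end{proof}

The assumption on $N$ cannot be weakened.
The following is in the spirit of Jung's characterization of amenability \cite{J}, and its proof is the flip argument of Connes \cite{C} and Effros--Rosenberg \cite{ER}.

\begin{prop}\label{sharp}
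If $N$ is not AFD, then there are a factor $M$ of type $\mathrm{III}_1$ and two elements of $\Emb(N,M)$ which satisfy condition \textup{(1)} of Theorem \ref{main} but not condition \textup{(2)}.
\end{prop}
\begin{proof}
Let $Q\subset B(H)$ be the free product of $N$ and $L^\infty[0,1]$ with respect to faithful normal states.
A free product of two nontrivial algebras, one of them diffuse, is a factor \cite[Theorem 3.4]{U}.
There is a faithful normal conditional expectation $E:Q\to N$.
Put $M:=Q\otimes Q\otimes R_\infty$, where $R_\infty$ is the AFD factor of type $\mathrm{III}_1$.
Then $M$ is a factor of type $\mathrm{III}_1$.
The embeddings $\rho(a):=a\otimes1\otimes1$ and $\sigma(a):=1\otimes a\otimes1$ have faithful left inverses, and (1) holds because $\Z(\tilde M)=\C$.

Suppose that (2) holds with unitaries $u_n$.
Take normal states $\eta$ of $B(H)$ and $\eta'$ of $R_\infty$, and define ucp maps $\Theta_n:B(H)\to N$ by
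\[ \Theta_n(y):=(\eta\otimes E\otimes\eta')\bigl(u_n(y\otimes1\otimes1)u_n^*\bigr). \]
By Lemma \ref{strong}, $\Theta_n(a)\to a$ $\sigma$-weakly for $a\in N$.
A cluster point of $\{\Theta_n\}$ in the pointwise $\sigma$-weak topology is a norm one projection of $B(H)$ onto $N$.
So $N$ is injective, a contradiction.
\end{proof}

One half of the distance formula needs no assumption on $N$, and we prove it at once.

\begin{proof}[Proof of the inequality $\geq$ in \eqref{formula}]
By the second identity of \eqref{rules}, the number $\|\widehat{\omega\circ\Phi}-\widehat{\omega\circ\Psi}\|$ is positively homogeneous in $\omega$.
So Lemmas \ref{invariant} and \ref{K} give
\[ \delta(\Phi,\Psi)=\sup_{\|z\|\leq1}\ \sup_{0\neq\omega\in N_*^+}\frac{|\hat\omega((T_\Phi-T_\Psi)(z))|}{\omega(1)}=\|K\circ(T_\Phi-T_\Psi)\| . \]
Markov maps intertwine the operators $K$ of the two flows.
Hence
\begin{equation}\label{deltaT}
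\delta(\Phi,\Psi)=\|(T_\Phi-T_\Psi)\circ K\| .
\end{equation}
Taking for $S$ a single state and applying Theorem \ref{HS} (1), we get $D(\Phi,\Psi)\geq\delta(\Phi,\Psi)$.
\end{proof}

For the other half, we must find one unitary which works for finitely many functionals at the same time.
In Section \ref{filt}, we show that these functionals almost factor through a conditional expectation onto a finite dimensional subalgebra.
A left inverse with values in that subalgebra is described by states with \emph{orthogonal} supports.
In Section \ref{match}, we move these states independently of each other.
Section \ref{real} treats the range of the invariant.

\section{Approximation by finite dimensional subalgebras}\label{filt}
By a \emph{filtration} of $N$ we mean an increasing sequence of unital von Neumann subalgebras $B_n$, together with normal conditional expectations $E_n:N\to B_n$, such that
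\[ \|\omega\circ E_n-\omega\|\to0\qquad(\omega\in N_*). \]
We need a finite dimensional filtration of every AFD algebra.
This is essentially known: for type III, see Junge--Ruan--Xu \cite{JRX} and the stronger statement in \cite[Lemma 3.1]{GHZ}.
We include a proof covering all types.
Like theirs, it goes through the central decomposition.

\begin{lemm}\label{typeI}
If $N$ has a filtration by finite algebras of type $\mathrm{I}$, then it has a filtration by finite dimensional algebras.
\end{lemm}
\begin{proof}
Let $(B_n,E_n)$ be the given filtration.
Let $F$ be a unital finite dimensional subalgebra of some $B_m$, let $S\subset N_*$ be finite, and let $\epsilon>0$.
We will find a finite dimensional $F'\supset F$, contained in some $B_n$, and a normal conditional expectation $E':N\to F'$ with $\|\omega\circ E'-\omega\|<4\epsilon$ for $\omega\in S$.
As $N_*$ is separable, the lemma then follows by induction.

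Choose $n\geq m$ with $\|\omega\circ E_n-\omega\|<\epsilon$ for $\omega\in S$, and put $B:=B_n$.
Let $\{e^k_{ij}\}$ be matrix units of $F$.
Since $B$ is finite of type I, there is a countable partition of unity $\{z_r\}$ in $\Z(B)$ such that each $e^k_{11}z_r$ is a finite, possibly empty, orthogonal sum of abelian projections with central support $z_r$.
For fixed $r$, these abelian projections are mutually equivalent.
So the matrix units of $Fz_r$ can be refined to a single full system of matrix units with abelian diagonal entries.
In other words,
\[ Bz_r=Q_r\otimes A_r,\qquad Fz_r\subset Q_r\otimes1, \]
where $Q_r$ is a matrix algebra and $A_r$ is abelian.

Choose $R$ so that $z:=\sum_{r>R}z_r$ satisfies $\|\omega|_{Bz}\|<\epsilon$ for $\omega\in S$.
By martingale convergence, there are normal conditional expectations $G_r$ of $A_r$ onto unital finite dimensional subalgebras $A_r^0$ with
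\[ \sum_{r\leq R}\|\omega\circ(\id\otimes G_r)-\omega|_{Bz_r}\|<\epsilon\qquad(\omega\in S). \]
Let $G'$ be any normal conditional expectation of $Bz$ onto $Fz$; one is given by \eqref{Lambda}.
Then
\[ F':=Fz\oplus\bigoplus_{r\leq R}Q_r\otimes A_r^0,\qquad E':=\Bigl(G'\oplus\bigoplus_{r\leq R}\id\otimes G_r\Bigr)\circ E_n \]
have the required properties.
\end{proof}

\begin{prop}\label{filtration}
Every AFD von Neumann algebra $N$ has a filtration by finite dimensional algebras.
\end{prop}
\begin{proof}
First let $N$ be a factor.
We claim that there are a faithful normal state $\varphi$ and an increasing sequence of unital $\sigma^\varphi$-invariant finite type I subalgebras $B_n$ generating $N$.
If $N$ is not of type $\mathrm{III}_0$, then by Connes \cite{C} and Haagerup \cite{H} it is a finite or infinite tensor product of matrix algebras with respect to faithful states, possibly tensored with $B(\ell^2)$.
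We take the product state and the partial products, using for $B(\ell^2)$ a diagonal state and the subalgebras $M_n(\C)\oplus\C$.
If $N$ is of type $\mathrm{III}_0$, then by \cite{C} it is the algebra of the orbit equivalence relation of one nonsingular transformation.
Up to a null set, this relation is an increasing union of equivalence relations with finite classes (see \cite{CFW}).
We take their algebras as $B_n$, and as $\varphi$ a faithful normal state which factors through the expectation onto the Cartan subalgebra.
This proves the claim.

By Takesaki's theorem \cite[Theorem IX.4.2]{T}, there are $\varphi$-preserving normal conditional expectations $E_n:N\to B_n$.
The functionals $\varphi(a\,\cdot)$ with $a\in\bigcup_nB_n$ are norm dense in $N_*$, and each of them is $E_n$-invariant for large $n$.
So $(B_n,E_n)$ is a filtration, and Lemma \ref{typeI} settles the case of factors.

In general, write $N=\int_X^\oplus N_x\,d\mu(x)$ on $L^2(X,\mu;H)$, where $(X,\mu)$ is a standard probability space, $H$ is separable and the $N_x$ are factors.
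After removing a null set, all $N_x$ are AFD \cite[Proposition 6.5]{C}, and there are Borel maps $a_r,b_r:X\to B(H)$, $r\in\mathbf{N}$, whose values at $x$ form strongly dense subsets of the unit balls of $N_x$ and $N_x'$, respectively.

By \eqref{Lambda}, a normal conditional expectation $E_c$ of $B(H)$ onto a unital finite dimensional subalgebra $F_c$ is specified by a finite list $c$ of matrix units and normal states.
With the strong$^*$ topology for the former and the norm topology for the latter, these lists form a standard Borel space $C$.
Let $Y\subset X\times C^{\mathbf{N}}$ consist of those $(x,(c_n))$ for which
\[ F_{c_n}\subset F_{c_{n+1}}\subset N_x\quad(n\in\mathbf{N}),\qquad \|(\eta\circ E_{c_n}-\eta)|_{N_x}\|\to0\quad(\eta\in B(H)_*). \]
The set $Y$ is Borel.
Indeed, the inclusions say that the matrix units of $c_n$ are fixed by $E_{c_{n+1}}$ and commute with all $b_r(x)$.
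The norm is a supremum over the elements $a_r(x)$, and it suffices to test a countable dense set of $\eta$.
The set $Y$ projects onto $X$, by the case of factors and because normal states of $N_x$ extend to normal states of $B(H)$.
The Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke} gives a $\mu$-measurable section $x\mapsto(c_n(x))$.

The algebras $B_n:=\int_X^\oplus F_{c_n(x)}\,d\mu(x)$ are increasing and finite of type I, and $E_n:=\int_X^\oplus E_{c_n(x)}|_{N_x}\,d\mu(x)$ is a normal conditional expectation onto $B_n$.
For $\omega=\int_X^\oplus\omega_x\,d\mu(x)\in N_*$, dominated convergence gives
\[ \|\omega\circ E_n-\omega\|\leq\int_X\|\omega_x\circ E_{c_n(x)}|_{N_x}-\omega_x\|\,d\mu(x)\to0 . \]
A second application of Lemma \ref{typeI} finishes the proof.
\end{proof}

\section{Approximation of left inverses}\label{match}
In this section $M$ is an arbitrary von Neumann algebra.
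Two embeddings of a finite dimensional algebra into $M$ need not be unitarily equivalent, so we work with partial isometries first.

\begin{lemm}\label{corner}
Let $p,q\in M$ be projections, let $\varphi,\psi\in M_*^+$ satisfy $s(\varphi)\leq p$ and $s(\psi)\leq q$, and let $\epsilon>0$.
Then there are a partial isometry $v\in qMp$ and $\chi\in M_*^+$ with $s(\chi)\leq v^*v$ such that
\[ \|\varphi-\chi\|+\|v\chi v^*-\psi\|\leq\|\hat\varphi-\hat\psi\|+\epsilon . \]
\end{lemm}
\begin{proof}
All three norms are additive under a decomposition of $M$ into two direct summands.
By the comparison theorem, we may therefore assume that $p\precsim q$ or $q\precsim p$.

Suppose that $w^*w=p$ and $ww^*\leq q$.
Both $w\varphi w^*$ and $\psi$ are supported under $q$, and $\widehat{w\varphi w^*}=\hat\varphi$.
Theorem \ref{HS} (1), applied in $qMq$, gives a unitary $u$ of $qMq$ with
\[ \|uw\varphi w^*u^*-\psi\|\leq\|\hat\varphi-\hat\psi\|+\epsilon . \]
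We take $v:=uw$ and $\chi:=\varphi$.

If $q\precsim p$, the same argument gives $v'\in pMq$ with $v'^*v'=q$ and $\|v'\psi v'^*-\varphi\|\leq\|\hat\varphi-\hat\psi\|+\epsilon$.
We take $v:=v'^*$ and $\chi:=v'\psi v'^*$.
\end{proof}

\begin{lemm}\label{unitary}
Let $V\in M$ be a partial isometry and put $e:=V^*V$.
There are unitaries $u_n\in M$ such that $u_ne\to V$ strongly.
\end{lemm}
\begin{proof}
Cutting by a central projection, we may assume that $e$ is finite or properly infinite.
If $e$ is finite, then $1-e\sim1-VV^*$, so $V$ extends to a unitary.
If $e$ is properly infinite, choose projections $e_n\nearrow e$ with $e-e_n\sim e$.
Then $1-e_n=(1-e)+(e-e_n)\sim1$, and likewise $1-Ve_nV^*\sim1$.
So there is a unitary $u_n$ with $u_ne_n=Ve_n$, and $u_ne-V=(u_n-V)(e-e_n)\to0$ strongly.
\end{proof}

\begin{lemm}\label{finite}
Let $F$ be finite dimensional and let $\Phi,\Psi:M\to F$ be left inverses.
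Then $\inf_u\|\Phi^u-\Psi\|\leq\delta(\Phi,\Psi)$, where $u$ runs over the unitaries of $M$.
\end{lemm}
\begin{proof}
Write $\Phi=\Lambda_{\rho,\varphi}$ and $\Psi=\Lambda_{\sigma,\psi}$ as in \eqref{Lambda}, with $\varphi_k=\omega_k\circ\Phi$ and $\psi_k=\omega_k\circ\Psi$.
Let $\epsilon>0$.
Lemma \ref{corner} gives partial isometries $v_k\in\sigma(e^k_{11})M\rho(e^k_{11})$ and $\chi_k\in M_*^+$ with $s(\chi_k)\leq v_k^*v_k$ such that $\chi_k':=v_k\chi_kv_k^*$ satisfies
\begin{equation}\label{block}
\|\varphi_k-\chi_k\|+\|\chi_k'-\psi_k\|\leq\delta(\Phi,\Psi)+\epsilon .
\end{equation}
The summands of
\[ V:=\sum_{k,i}\sigma(e^k_{i1})v_k\rho(e^k_{1i}) \]
are partial isometries with orthogonal initial projections and orthogonal final projections.
So $V$ is a partial isometry.
With $e:=V^*V$, we have
\[ V\rho(e^k_{j1})=\sigma(e^k_{j1})v_k,\qquad e\rho(e^k_{j1})=\rho(e^k_{j1})v_k^*v_k . \]
Substituting these into \eqref{Lambda}, we get
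\[ \Lambda_{\rho,\chi}(V^*xV)=\Lambda_{\sigma,\chi'}(x),\qquad \Lambda_{\rho,\chi}(exe)=\Lambda_{\rho,\chi}(x)\qquad(x\in M). \]

Take $u_n$ as in Lemma \ref{unitary}.
Then $(\Lambda_{\rho,\chi})^{u_n}(x)=\Lambda_{\rho,\chi}((u_ne)^*x(u_ne))$.
In the standard representation of $M$, each of the finitely many matrix coefficients of $\Lambda_{\rho,\chi}$ has the form $x\mapsto\langle x\xi,\xi'\rangle$.
Since $u_ne\xi\to V\xi$ and $u_ne\xi'\to V\xi'$, it follows that
\[ \|(\Lambda_{\rho,\chi})^{u_n}-\Lambda_{\sigma,\chi'}\|\to0 . \]
Now
\[ \Phi^{u_n}-\Psi=\bigl[(\Lambda_{\rho,\varphi-\chi})^{u_n}+\Lambda_{\sigma,\chi'-\psi}\bigr]+\bigl[(\Lambda_{\rho,\chi})^{u_n}-\Lambda_{\sigma,\chi'}\bigr]. \]
The $k$-th block of the first bracket has norm at most the left hand side of \eqref{block}, and the norm of a map into $F$ is the maximum of the norms of its blocks.
Hence $\limsup_n\|\Phi^{u_n}-\Psi\|\leq\delta(\Phi,\Psi)+\epsilon$.
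\end{proof}

\begin{prop}\label{minimax}
Let $N$ be AFD and let $\Phi,\Psi:M\to N$ be left inverses, not necessarily faithful.
Then $D(\Phi,\Psi)=\delta(\Phi,\Psi)$.
\end{prop}
\begin{proof}
As before, $D(\Phi,\Psi)\geq\delta(\Phi,\Psi)$ by Theorem \ref{HS} (1).
Let $S$ be a finite subset of the unit ball of $N_*$ and let $\epsilon>0$.
By Proposition \ref{filtration}, there is a normal conditional expectation $E$ of $N$ onto a unital finite dimensional subalgebra $F$ with $\|\omega\circ E-\omega\|<\epsilon$ for $\omega\in S$.
If $\Phi$ and $\Psi$ are left inverses of $\rho$ and $\sigma$, then $E\circ\Phi$ and $E\circ\Psi$ are left inverses of $\rho|_F$ and $\sigma|_F$.
A state of $F$ composed with $E$ is a normal state of $N$, so $\delta(E\circ\Phi,E\circ\Psi)\leq\delta(\Phi,\Psi)$.
By Lemma \ref{finite}, there is a unitary $u$ with
\[ \|E\circ\Phi^u-E\circ\Psi\|<\delta(\Phi,\Psi)+\epsilon . \]
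Therefore every $\omega\in S$ satisfies
\[ \|\omega\circ\Phi^u-\omega\circ\Psi\|\leq2\|\omega-\omega\circ E\|+\|E\circ\Phi^u-E\circ\Psi\|<\delta(\Phi,\Psi)+3\epsilon . \qedhere \]
\end{proof}

\section{Realization of Markov maps}\label{real}
Throughout this section, $N$ is AFD, $M$ is of type III, and $T:\Z(\tilde M)\to\Z(\tilde N)$ is a faithful Markov map.
As in \cite{HM} and \cite{GHZ}, the states we need are supplied by Theorem \ref{HS} (2).
We use Lemma \ref{finite} to make the successive stages converge.

\begin{lemm}\label{stage}
Let $E$ be a normal conditional expectation of $N$ onto a unital finite dimensional subalgebra $F$.
Then there are a unital $*$-homomorphism $\rho:F\to M$ and a left inverse $\Phi$ of it with
\[ \widehat{\omega\circ\Phi}=\widehat{\omega\circ E}\circ T\qquad(\omega\in F_*^+). \]
\end{lemm}
\begin{proof}
Since $T$ is positive and equivariant, the states $\widehat{\omega_k\circ E}\circ T$ satisfy the inequalities in Theorem \ref{HS} (2).
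So they equal $\hat\psi_k$ for normal states $\psi_k$ of $M$.
Choose isometries $s_{k,i}\in M$, $1\leq i\leq d_k$, with $\sum_{k,i}s_{k,i}s_{k,i}^*=1$, and put
\[ \rho(e^k_{ij}):=s_{k,i}s_{k,j}^*,\qquad \varphi_k:=s_{k,1}\psi_ks_{k,1}^*,\qquad \Phi:=\Lambda_{\rho,\varphi}. \]
The required identity holds for $\omega=\omega_k$.

Any $\omega\in F_*^+$ can be diagonalized as $\omega=\sum_rc_rw_r\omega_{k(r)}w_r^*$, where $c_r>0$ and the $w_r\in F$ are partial isometries with orthogonal ranges and $w_r^*w_r=e^{k(r)}_{11}$.
For any left inverse $\Theta$ with values in $F$, formulas \eqref{bimod} and \eqref{rules} give
\[ \widehat{\omega\circ\Theta}=\sum_rc_r\,\widehat{\omega_{k(r)}\circ\Theta}\circ\theta_{\log c_r}. \]
We apply this to $\Theta=\Phi$ and to $\Theta=E$, and use the equivariance of $T$.
\end{proof}

\begin{prop}\label{existence}
There is $(\rho,\Phi)\in\Emb(N,M)$ with $T_\Phi=T$.
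\end{prop}
\begin{proof}
Let $(F_n,E_n)$ be a finite dimensional filtration of $N$.
Each $E_l$ is a normal map of finite rank, so after passing to a subsequence we have
\[ \|E_l\circ E_n-E_l\|\leq2^{-n}\qquad(l<n). \]
Let $(\rho_n,\Phi_n)$ be given by Lemma \ref{stage} for $E_n$.
The map $E_n\circ\Phi_{n+1}$ is a left inverse of $\rho_{n+1}|_{F_n}$.
For a state $\omega$ of $F_n$, the functional which it induces on $\Z(\tilde M)$ is $\hat\eta\circ T$ with $\eta:=\omega\circ E_n\circ E_{n+1}$.
Thus Theorem \ref{HS} (1) gives
\[ \delta(E_n\circ\Phi_{n+1},\Phi_n)\leq\|E_n\circ E_{n+1}-E_n\|\leq2^{-n-1}. \]
The conclusion of Lemma \ref{stage} is stable under unitary conjugation.
So by Lemma \ref{finite} we may conjugate the pairs one after another and assume that $\|E_n\circ\Phi_{n+1}-\Phi_n\|\leq2^{-n}$ for all $n$.
For $l<n$, we then have
\[ \|E_l\circ\Phi_{n+1}-E_l\circ\Phi_n\|\leq\|E_l-E_l\circ E_n\|+\|E_n\circ\Phi_{n+1}-\Phi_n\|\leq2^{1-n}. \]
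The functionals which factor through some $E_l$ are dense in $N_*$.
It follows that $\omega\circ\Phi_n$ converges in norm for every $\omega\in N_*$.
The limit is $\omega\circ\Phi_\infty$ for a normal ucp map $\Phi_\infty:M\to N$, and
\begin{equation}\label{limit}
\widehat{\omega\circ\Phi_\infty}=\lim_n\widehat{\omega\circ E_n}\circ T=\hat\omega\circ T\qquad(\omega\in N_*^+).
\end{equation}

Next we construct the embedding.
Let $\beta:N\to M$ be a cluster point of the ucp maps $\rho_n\circ E_n$ in the pointwise $\sigma$-weak topology.
For $a\in N$ and $\omega\in N_*$, we have
\[ |\omega(\Phi_\infty(\rho_n(E_n(a))))-\omega(E_n(a))|\leq\|\omega\circ\Phi_\infty-\omega\circ\Phi_n\|\,\|a\|\to0 . \]
Hence $\Phi_\infty\circ\beta=\id_N$.
Let $q$ be the support of $\Phi_\infty$, so that $\Phi_\infty(x)=\Phi_\infty(qxq)$ and $\Phi_\infty$ is faithful on $qMq$.
The ucp map $\pi:=q\beta(\cdot)q:N\to qMq$ still satisfies $\Phi_\infty\circ\pi=\id_N$.
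The Schwarz inequality gives $\pi(a^*a)\geq\pi(a)^*\pi(a)$ and
\[ a^*a=\Phi_\infty(\pi(a^*a))\geq\Phi_\infty(\pi(a)^*\pi(a))\geq a^*a . \]
By faithfulness, $\pi(a^*a)=\pi(a)^*\pi(a)$, so $\pi$ is a $*$-homomorphism.
If $a_i\nearrow a$ in $N_+$, then $\pi(a)-\sup_i\pi(a_i)$ is a positive element of $qMq$ annihilated by $\Phi_\infty$.
So $\pi$ is normal.

Let $z\in\Z(M)$ be a projection with $zq=0$.
By \eqref{limit} and \eqref{recover}, we have $\hat\omega(T(z))=\omega(\Phi_\infty(z))=0$ for all $\omega\in N_*^+$.
Lemma \ref{K} gives $T(z)=0$, and so $z=0$.
Thus $q$ has central support $1$.
As $M$ is $\sigma$-finite and of type III, there is an isometry $w\in M$ with $ww^*=q$.
Put $\rho:=w^*\pi(\cdot)w$ and $\Phi:=\Phi_\infty(w\cdot w^*)$.
Then $(\rho,\Phi)\in\Emb(N,M)$, and $\widehat{\omega\circ\Phi}=\hat\omega\circ T$ by \eqref{rules} and \eqref{limit}.
Lemma \ref{invariant} gives $T_\Phi=T$.
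\end{proof}

\section{The proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Formula \eqref{formula} follows from Proposition \ref{minimax} and \eqref{deltaT}.
Condition (2) says that $D(\Phi,\Psi)=0$.
By Theorem \ref{HS} (1), condition (3) says that $\delta(\Phi,\Psi)=0$.
Since $(T_\Phi-T_\Psi)\circ K=K\circ(T_\Phi-T_\Psi)$ and $K$ is injective, condition (1) says that $\|(T_\Phi-T_\Psi)\circ K\|=0$.
These three numbers are equal, so the conditions are equivalent.
The last assertion is Proposition \ref{existence}.
\end{proof}

\section{Appendix (Approximate unitary equivalence of families of normal states)}
Proposition \ref{minimax} also applies when no embedding is given in advance, because a family of normal functionals generates one.
The result is an analogue, for all AFD algebras, of the classical criterion for the simultaneous unitary equivalence of matrices by traces of words.
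Functions in $C_c((0,\infty))$ are extended by $f(0)=0$.

\begin{theo}\label{families}
Let $M$ be an AFD von Neumann algebra, and let $\{\varphi_i\}_{i\in I}$ and $\{\psi_i\}_{i\in I}$ be families in $M_*^+$.
Then \textup{(1)} and \textup{(2)} below are equivalent.

\medskip

\textup{(1)} For all $m\geq1$, $i_1,\dots,i_m\in I$, $f_1,\dots,f_m\in C_c((0,\infty))$ and $z\in\Z(\tilde M)$,
\[ \tau\bigl(zf_1(h_{\varphi_{i_1}})\cdots f_m(h_{\varphi_{i_m}})\bigr)=\tau\bigl(zf_1(h_{\psi_{i_1}})\cdots f_m(h_{\psi_{i_m}})\bigr). \]

\textup{(2)} There are unitaries $u_n\in M$ such that $\|u_n\varphi_iu_n^*-\psi_i\|\to0$ for every $i\in I$.
\end{theo}

The traces in (1) are finite, since \eqref{recover} gives $\tau(1_{(c,\infty)}(h_\varphi))=\varphi(1)/c$ for $c>0$.

\begin{proof}[Proof of \textup{(2)} $\Rightarrow$ \textup{(1)}]
The left hand side of (1) does not change when every $\varphi_i$ is replaced by $u_n\varphi_iu_n^*$.
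So it is enough to show that $\chi_n\to\chi$ in $M_*^+$ implies $f(h_{\chi_n})\to f(h_\chi)$ in $L^1(\tilde M,\tau)$, for $f\in C_c((0,\infty))$.
We have $h_{\chi_n}\to h_\chi$ in measure.
The resolvent identity gives $(1+h_{\chi_n})^{-1}\to(1+h_\chi)^{-1}$ in measure, and the Weierstrass theorem then gives $f(h_{\chi_n})-f(h_\chi)\to0$ in measure.
These differences are uniformly bounded, and so are the traces of their supports.
Hence they tend to $0$ in $L^1(\tilde M,\tau)$.
\end{proof}

\begin{proof}[Proof of \textup{(1)} $\Rightarrow$ \textup{(2)}]
If all $\varphi_i$ vanish, then so do all $\psi_i$, and we exclude this case.
Let $A_0$ be the $*$-algebra generated by the elements $f(h_{\varphi_i})$, for $i\in I$ and $f\in C_c((0,\infty))$, and let $A$ be its $\sigma$-weak closure.
Define $B_0$ and $B$ in the same way from $\{\psi_i\}$.
The units of $A$ and $B$ may be smaller than $1$.
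Since $\theta_s(f(h_{\varphi_i}))=f(e^{-s}h_{\varphi_i})$, these algebras are $\theta$-invariant.

\smallskip
\emph{An isomorphism from $A$ to $B$.}
The elements of $A_0$ are $\tau$-integrable, so $\tau$ is semifinite on $A$.
Moreover, $A_0$ is dense in $L^1(A,\tau)$ and in $L^2(A,\tau)$.
Indeed, let $\xi$ belong to $A$ or to $L^2(A,\tau)$, and suppose that $\tau(\xi a)=0$ for all $a\in A_0$.
For each $a\in A_0$, the element $\xi a\in L^1(A,\tau)$ annihilates the $\sigma$-weakly dense algebra $A_0$.
So $\xi A_0=0$, and $\xi=0$.
The same holds for $B_0$.

By (1) with $z=1$, the assignment $f(h_{\varphi_i})\mapsto f(h_{\psi_i})$ preserves the $L^2$-norm of every linear combination of words.
So it defines a $*$-isomorphism $A_0\to B_0$, which extends to a unitary $L^2(A,\tau)\to L^2(B,\tau)$.
This unitary implements a normal $*$-isomorphism $\pi:A\to B$ extending the assignment.
For $y\in A_+$, Kaplansky's density theorem gives $\tau(y)=\sup\{\tau(a^*ya)\mid a\in A_0,\ \|a\|\leq1\}$, and similarly in $B$.
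Hence $\tau\circ\pi=\tau$.
Checking on generators, we see that $\pi$ commutes with $\theta$.
By normality, $\pi(e_{\varphi_i})=e_{\psi_i}$.
Finally, (1) and the density of $A_0$ in $L^1(A,\tau)$ give
\begin{equation}\label{central}
\tau(z\pi(a))=\tau(za)\qquad(z\in\Z(\tilde M),\ a\in A\cap L^1(A,\tau)).
\end{equation}

\smallskip
\emph{Two left inverses.}
Let $E_A:\tilde M\to A$ be the compression by the unit of $A$, followed by the $\tau$-preserving conditional expectation onto $A$.
It is characterized by $\tau(aE_A(x))=\tau(ax)$ for integrable $a\in A$.
Since $\theta$ scales $\tau$ and preserves $A$, it commutes with $E_A$.
Define $E_B$ in the same way, and put
\[ N:=A^\theta=A\cap M,\qquad \Phi:=E_A|_M,\qquad \Psi:=\pi^{-1}\circ E_B|_M . \]
Then $\Phi,\Psi:M\to N$ are left inverses of the inclusion map and of $\pi|_N$, respectively.
The algebra $N$ is the range of a conditional expectation on a corner of $M$.
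So it is injective, and hence AFD.

Put $\eta_i:=\varphi_i|_N$.
For $x\in M$, formula \eqref{recover} gives
\begin{align*}
\eta_i(\Phi(x))&=\tau(e_{\varphi_i}E_A(x))=\tau(e_{\varphi_i}x)=\varphi_i(x),\\
\eta_i(\Psi(x))&=\tau(e_{\varphi_i}\pi^{-1}(E_B(x)))=\tau(e_{\psi_i}E_B(x))=\psi_i(x).
\end{align*}
So (2) will follow from $D(\Phi,\Psi)=0$.
By Proposition \ref{minimax}, it remains to show that $\delta(\Phi,\Psi)=0$.

\smallskip
\emph{Comparison of the densities.}
Let $\omega\in N_*^+$, and extend it to $\omega'\in A_*^+$.
Define a normal weight on $A$ by $\gamma(a):=\int_\R\omega'(\theta_s(a))\,ds$.
The functionals $\omega'\circ E_A$ and $\omega'\circ\pi^{-1}\circ E_B$ are normal extensions of $\omega\circ\Phi$ and $\omega\circ\Psi$ to $\tilde M$.
Since $E_A$, $E_B$ and $\pi$ commute with $\theta$, the dual weights are
\[ \omega\circ\Phi\circ W=\gamma\circ E_A,\qquad \omega\circ\Psi\circ W=\gamma\circ\pi^{-1}\circ E_B . \]
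As $\gamma\circ E_A$ is semifinite, so is $\gamma$.
Write $\gamma=\tau(k\,\cdot)$, with $k$ positive, self-adjoint and affiliated with $A$.
Then the two dual weights are $\tau(k\,\cdot)$ and $\tau(\pi(k)\,\cdot)$ on $\tilde M$.
Thus $h_{\omega\circ\Phi}=k$ and $h_{\omega\circ\Psi}=\pi(k)$.
In particular, $e_{\omega\circ\Phi}$ is a projection of finite trace in $A$, and $e_{\omega\circ\Psi}=\pi(e_{\omega\circ\Phi})$.
Now \eqref{central} gives $\widehat{\omega\circ\Phi}=\widehat{\omega\circ\Psi}$.
\end{proof}

\begin{rema}
Let $\Phi$ and $\Psi$ be any normal positive maps from an AFD algebra $M$ to a von Neumann algebra $Q$.
Applied to the families $\{\omega\circ\Phi\}$ and $\{\omega\circ\Psi\}$ indexed by $\omega\in Q_*^+$, Theorem \ref{families} decides whether $\Phi^{u_n}\to\Psi$ pointwise in norm on $Q_*$ for some unitaries $u_n\in M$.
For the AFD factor of type $\mathrm{III}_1$, only $z=1$ has to be tested in condition (1), and we obtain a version of the Connes--St\o rmer transitivity theorem \cite{CS} for families of states.
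\end{rema}

\end{document}
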